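# On the Undecidability of Positivity for Degree-1 Holonomic Sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** A holonomic sequence has *degree 1* if it satisfies a single recurrence
$$(a_0n+b_0)u_n+(a_1n+b_1)u_{n-1}+\dots+(a_rn+b_r)u_{n-r}=0 .$$
These are the simplest holonomic sequences beyond those with constant coefficients. At order two, Kenison et al. reduced their Positivity Problem to zero tests for periods and related integrals, and showed it to be interreducible with Ultimate Positivity.

We prove two main results about higher orders. First, Positivity and Ultimate Positivity are undecidable for rational degree-1 sequences of a fixed order. In fact there is a single degree-1 sequence for which one cannot decide which linear inequalities hold among its consecutive terms. Second, at degree 2 the Ultimate Positivity Problem is $\Sigma^0_2$-complete, and so is strictly harder than Positivity. The main tool is a sampling theorem, which realises trigonometric sums with polynomial phases in the Taylor coefficients of a function $P(x)e^{R(x)}$, with $P$ a polynomial and $R$ a rational function over $\mathbb Q$.

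## 1 Introduction

A sequence $\langle u_n\rangle_{n\ge0}$ of rational numbers is *holonomic* (or *P-recursive*) if it obeys a recurrence
$$g_0(n)u_n+g_1(n)u_{n-1}+\dots+g_r(n)u_{n-r}=0\qquad(n\ge r),\tag{1.1}$$
where $g_0,\dots,g_r\in\mathbb Q[n]$ and $g_0(n)\ne0$ for all integers $n\ge r$. The *order* of the recurrence is $r$, and its *degree* is the largest degree of the $g_j$. A sequence is given to an algorithm by its recurrence and the values $u_0,\dots,u_{r-1}$. The *Positivity Problem* asks whether $u_n\ge0$ for all $n$. The *Ultimate Positivity Problem* asks whether this holds for all large $n$.

Degree 0 gives the *C-finite* sequences. For these, Positivity is decidable up to order five, while a procedure at order six would settle open questions in Diophantine approximation [18]. When the characteristic roots are simple, Ultimate Positivity is decidable at every order [19]. Recent preprints establish the same for Positivity [3] and decide the Skolem Problem [3, 9].

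Degree 1 is the next case. It includes the Motzkin numbers and the values of the Legendre, Laguerre and Hermite polynomials at rational points. Kenison et al. [12] studied degree-1 sequences of order two. They reduced Positivity to Minimality, and Minimality to the vanishing of periods, exponential periods and period-like integrals. They also showed that Positivity and Ultimate Positivity are interreducible in this class. Further results at order two appear in [6, 17]. At higher orders there are algorithms that succeed under additional hypotheses [5, 8, 11]. On the negative side, Positivity is undecidable for nonlinear polynomial recurrences [16]. We know of no published undecidability result for linear recurrences with polynomial coefficients.

Our concern is how small the degree can be in an undecidability theorem. A reduction from Hilbert's tenth problem has to evaluate a polynomial in many unknowns, and the natural way to do so is to add and multiply holonomic sequences. These operations raise the degree. A degree-1 sequence, by contrast, has a generating function that satisfies a scalar differential equation of order one. Such sequences are closed under neither sums nor products, so the whole reduction has to fit inside one first-order equation.

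**Main results.** We prove the following for rational holonomic sequences.

1. At degree 1 and a fixed order, Positivity is $\Pi^0_1$-complete and Ultimate Positivity is undecidable (Theorem 5.1 and Corollary 5.2). The degree cannot be lowered unless these problems are undecidable for C-finite sequences.
2. There are a fixed degree-1 sequence $\langle w_n\rangle_n$ and a fixed $d$ such that it is undecidable, given integers $c_0,\dots,c_d$, whether $c_0w_n+\dots+c_dw_{n+d}\ge0$ for all $n$ (Corollary 5.3).
3. At degree 2 and a fixed order, Ultimate Positivity is $\Sigma^0_2$-complete. Hence it does not reduce to Positivity (Theorem 6.1).

The proof has two parts. Section 3 encodes a Diophantine equation in the sign of a trigonometric sum with polynomial phases. The use of sines to detect integers goes back to Richardson [20]. Laczkovich [13] removed the constant $\pi$ from such arguments, using nested sines. A related encoding by nested fractional parts appears in [1]. Neither nesting nor $\pi$ is available to us. We replace them with a construction based on Pell's equation, a standard device in work on Hilbert's tenth problem.

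Section 4 places the terms of the sum at different roots of unity, as singularities of one function $Pe^R$. A much stronger singularity, common to all these points, makes the Taylor coefficients sample the sum at a fine sequence of arguments. The saddle-point estimate used there follows Hayman [7].

## 2 Preliminaries

We write $\mathbb N=\{0,1,\dots\}$, use $\|\cdot\|$ for the maximum norm, and denote by $[x^n]f$ the coefficient of $x^n$ in $f$.

### 2.1 Recurrences and generating series

We need the classical passage from differential equations to recurrences.

**Lemma 2.1.** *Let $f=\sum f_nx^n\in\mathbb Q[[x]]$ be annihilated by a linear differential operator of order $m$ over $\mathbb Q(x)$.*

1. *From the operator one can compute $n_0$ and a recurrence (1.1) of degree at most $m$ for $\langle f_{n+n_0}\rangle_n$. Its order is bounded in terms of $m$ and the degrees of the coefficients of the operator.*
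2. *Suppose that $f=Pe^R$, where $0\ne P\in\mathbb Q[x]$, $R\in\mathbb Q(x)$ and $R(0)=0$. Then one can take $m=1$ and any $n_0>\deg P$.*

*Proof.* Put $\theta=x\,d/dx$. After multiplication by a rational function, the operator becomes $\sum_{j=0}^rx^jh_j(\theta)$ with $\deg h_j\le m$ and $h_0\neq0$. Comparing coefficients gives $\sum_jh_j(n-j)f_{n-j}=0$. Any $n_0\in\mathbb N$ exceeding the integer roots of $h_0$ will do.

For the second item write $P=x^vP_*$ and $R'=U/V$, with $P_*(0)V(0)\ne0$. Then
$$P_*V\,\theta f=(vP_*V+xP_*'V+xP_*U)f,$$
so $h_0(\theta)=P_*(0)V(0)(\theta-v)$. Its only root is $v\le\deg P$. ∎

### 2.2 Diophantine representations

The first result below is due to Davis, Putnam, Robinson and Matiyasevich [15]. The other two are used only in Section 6.

**Theorem 2.2.** *For every computably enumerable $S\subseteq\mathbb N$ there is an integer polynomial $\Pi$ such that $a\in S$ if and only if $\Pi(a,s_1,\dots,s_l)=0$ has a solution in $\mathbb N^l$.*

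**Theorem 2.3** (Matiyasevich [14]; see also [10])**.** *For every computably enumerable $\mathcal S\subseteq\mathbb N^2$ there is an integer polynomial $\Pi$ such that*
$$\Pi(a,j,s_1,\dots,s_l,2^{s_1},\dots,2^{s_l})=0$$
*has exactly one solution in $\mathbb N^l$ if $(a,j)\in\mathcal S$, and none otherwise.*

**Theorem 2.4** (Adleman and Manders [2])**.** *There are an integer polynomial $\Xi$ and a constant $C$ with the following property. For $v,s\in\mathbb N$, the equation $\Xi(v,s,\mathbf b)=0$ is solvable in natural numbers $\mathbf b$ if and only if $v=2^s$. In that case it has a solution with $\|\mathbf b\|\le\exp\big((\log(v+2))^C\big)$.*

Call a polynomial *even* if it lies in $\mathbb Z[z_1^2,\dots,z_k^2]$. In Theorem 2.2, replace $a$ and each $s_j$ by a sum of four squares. This gives even polynomials $D$ and $Z$ with
$$S=\{Z(\mathbf z):\mathbf z\in\mathbb Z^k,\ D(\mathbf z)=0\}.\tag{2.1}$$

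### 2.3 Trigonometric sums

Let $\mathbb K=\mathbb Q(i,\sqrt2)$, the eighth cyclotomic field. A *phase* is a polynomial in $t$ with coefficients in $i\mathbb Z[\sqrt2]$. A *trigonometric sum* is a finite formal sum
$$F=\sum_\phi F_\phi\,e^{\phi}$$
over phases $\phi$, with *amplitudes* $F_\phi\in\mathbb K[t,t^{-1}]$. These sums form a ring, and they can be evaluated at any real $t>0$. Note that $|e^{\phi(t)}|=1$ for such $t$.

The group $\operatorname{Gal}(\mathbb K/\mathbb Q)$ acts on this ring through the coefficients of both amplitudes and phases. We call $F$ *rational* if it is fixed by the action, that is, if $\sigma F_\phi=F_{\sigma\phi}$ for all $\sigma$ and $\phi$. Rational sums form a subring, and they take real values.

For $j\ge1$, the sums $\cos t^j$, $\sin t^j$ and $\cos(\sqrt2t^j)$ are rational. The sums $\sqrt2t^j$ and $\sin(\sqrt2t^j)$ are multiplied by the sign $\sigma(\sqrt2)/\sqrt2$ under $\sigma$.

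## 3 Diophantine Equations and Trigonometric Sums

In this section we translate membership in a computably enumerable set into a sign condition in one real variable.

**Theorem 3.1.** *Let $S\subseteq\mathbb N$ be computably enumerable. There are rational trigonometric sums $F_0,F_1,F_2$ and constants $t_0,A\ge1$ such that the following hold for $a\in\mathbb N$ and $\Phi_a=F_0+aF_1+a^2F_2$.*

1. *If $a\notin S$, then $\Phi_a(t)\ge(1+a^2)/(4t)$ for all $t\ge t_0$.*
2. *If $a\in S$, then $\Phi_a\le-1$ on $[T,T+T^{-A}]$ for arbitrarily large $T$.*

Fix even polynomials $D,Z,Y$ in $k$ variables. The polynomial $Y$ is carried along for use in Section 6. Implied constants in this section depend only on $k,D,Z,Y$.

### 3.1 Integer points near a curve

Put $A_j=8^j$ for $0\le j\le k$ and $B_j=5\cdot8^{j-1}$ for $1\le j\le k$. Let $A=A_k+1$. Consider the curve
$$\gamma(t)=\big(\sqrt2t^{A_0},\dots,\sqrt2t^{A_k},\ t^{A_0},\dots,t^{A_k}\big)\in\mathbb R^{2k+2}.$$
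For $\mathbf m=(p_0,\dots,p_k,q_0,\dots,q_k)$, let $W(\mathbf m)=p_0^2-2q_0^2$. For $1\le j\le k$, let $X_j(\mathbf m)$ be the coefficient of $\sqrt2$ in
$$(p_j+q_j\sqrt2)(p_0-q_0\sqrt2)^{B_j}.$$
Thus $X_j$ is an integer form of degree $B_j+1$.

The next lemma says that the $X_j$ take arbitrary prescribed values at points of $\mathbb Z^{2k+2}$ close to the curve $\gamma/2\pi$.

**Lemma 3.2.** *Let $\eta$ be a sufficiently large power of $3+2\sqrt2$, and let $\mathbf z\in\mathbb Z^k$ satisfy $\|\mathbf z\|\le\eta$. There are $\mathbf m\in\mathbb Z^{2k+2}$ and $T\in[\eta,3\eta]$ such that $W(\mathbf m)=1$, $X_j(\mathbf m)=z_j$ for all $j$, and*
$$\|\gamma(t)-2\pi\mathbf m\|=O(1/\eta)\qquad\text{for } t\in[T,T+T^{-A}].$$

*Proof.* Write $\xi'$ for the conjugate of $\xi\in\mathbb Z[\sqrt2]$, so that $\eta'=1/\eta$. Put $\beta=\sqrt2/\pi$. We choose $\xi_0,\dots,\xi_k\in\mathbb Z[\sqrt2]$ so that the intervals
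$$I_j=\{t>0:|\beta t^{A_j}-\xi_j|\le1/\eta\}$$
are nested, and $I_j$ has length $\asymp\eta^{-A_j}$.

Take $\xi_0=\eta$. Then $I_0\subset[\eta,3\eta]$, and its length is $\asymp\eta^{-1}$.

Suppose $I_{j-1}$ has been constructed. Its image under $t\mapsto\beta t^{A_j}$ is an interval of length $\asymp\eta^{A_j-1-A_{j-1}}$, and $A_j-1-A_{j-1}\ge B_j+1$. The numbers $\eta^{B_j}(y+z_j\sqrt2)$ with $y\in\mathbb Z$ are spaced $\eta^{B_j}$ apart. For large $\eta$, the image therefore contains $[\xi_j-1,\xi_j+1]$ for some
$$\xi_j=\eta^{B_j}(y_j+z_j\sqrt2),\qquad y_j\in\mathbb Z .$$
Then $I_j\subset I_{j-1}$, and $I_j$ has length $\asymp\eta^{-1}\eta^{1-A_j}$, as required.

Since $\xi_j\asymp\eta^{A_j}$ and $|z_j|\le\eta$, we have $y_j=O(\eta^{A_j-B_j})$. Hence, for $j\geq1$,
$$\xi_j'=\eta^{-B_j}(y_j-z_j\sqrt2)=O(\eta^{A_j-2B_j})=O(\eta^{-2}).$$
Define $\mathbf m$ by $\xi_j=p_j+q_j\sqrt2$. Then $W(\mathbf m)=1$. Also $X_j(\mathbf m)=z_j$, because $\xi_j(\xi_0')^{B_j}=y_j+z_j\sqrt2$. For $t\in I_k$ and $0\le j\le k$ we have
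$$2\pi p_j=\pi(\xi_j+\xi_j')=\sqrt2t^{A_j}+O(1/\eta),\qquad 2\pi q_j=\beta^{-1}(\xi_j-\xi_j')=t^{A_j}+O(1/\eta).$$
Let $T$ be the left endpoint of $I_k$. For large $\eta$, the length of $I_k$ exceeds $T^{-A}$. ∎

### 3.2 Reading off the integer point

Trigonometric sums can recover $2\pi\mathbf m$ from $\gamma(t)$. We make all our conditions homogeneous, so that the factor $2\pi$ does no harm.

Each monomial in $X_1^2,\dots,X_k^2$ is a form of even degree in $\mathbf m$. Substitute $X=(X_1,\dots,X_k)$ into $D,Z,Y$ and multiply each monomial by a suitable power of $W$. We obtain integer forms $D^*,Z^*,Y^*$ of a common degree $2h\ge2$ such that
$$D^*=D(X),\qquad Z^*=Z(X),\qquad Y^*=Y(X)\qquad\text{whenever }W=1.\tag{3.1}$$
Changing the signs of all the $p_j$ at once fixes $W$ and multiplies $X_j$ by $(-1)^{B_j}$. It therefore fixes $D^*$, $Z^*$ and $Y^*$.

Let $\alpha\in\mathbb Q[w]$ be the Taylor polynomial of $\arcsin w$ of degree $4hA_k+1$. It is an odd polynomial. Define the vector $\tilde\gamma$ coordinatewise by
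$$\tilde\gamma_l=\gamma_l-\alpha(\sin\gamma_l).$$
For $G\in\{W,W^h,D^*,Z^*,Y^*\}$ put $\tilde G=G(\tilde\gamma)$.

A Galois automorphism $\sigma$ multiplies the first $k+1$ coordinates of $\tilde\gamma$ by $\sigma(\sqrt2)/\sqrt2$ and fixes the others. By the sign symmetry just noted, each $\tilde G$ is a rational trigonometric sum.

**Lemma 3.3.** *Suppose that $t\ge16$, $\mathbf m\in\mathbb Z^{2k+2}$ and $\|\gamma(t)-2\pi\mathbf m\|\le4t^{-1/2}$. Then each of the five forms $G$ satisfies*
$$\tilde G(t)=(2\pi)^{\deg G}G(\mathbf m)+O(1/t).$$

*Proof.* Write $\gamma_l(t)=2\pi m_l+\epsilon_l$, so that $|\epsilon_l|\le4t^{-1/2}\le1$. Then $\alpha(\sin\gamma_l(t))=\epsilon_l+O(|\epsilon_l|^{4hA_k+2})$. Hence
$$\|\tilde\gamma(t)-2\pi\mathbf m\|=O(t^{-2hA_k-1}).$$
Both vectors have norm $O(t^{A_k})$, and $G$ is homogeneous of degree at most $2h$. The claim follows from the mean value theorem. ∎

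### 3.3 The test function

For $a\in\mathbb N$ define
$$\Phi_a=t\sum_l(1-\cos\gamma_l)+\frac{a^2}{t}+(\tilde W-40)^2+(\tilde D^*)^2+(\tilde Z^*-a\tilde W^h)^2-2.\tag{3.2}$$
This has the form $F_0+aF_1+a^2F_2$, with $F_0,F_1,F_2$ rational. The constant $40$ stands in for $4\pi^2=39.47\ldots$.

Call $\mathbf z\in\mathbb Z^k$ a *witness for $a$* if $D(\mathbf z)=0$ and $Z(\mathbf z)=a$.

**Lemma 3.4.** *There is $t_0\ge16$, independent of $a$, for which the following hold.*

1. *If $t\ge t_0$ and $\Phi_a(t)<1$, then $a$ has a witness $\mathbf z$ with*
$$|\tilde Y^*(t)-(2\pi)^{2h}Y(\mathbf z)|\le1.\tag{3.3}$$
2. *Let $\eta$ be a power of $3+2\sqrt2$ that is sufficiently large in terms of $a$. Let $\mathbf z$ be a witness for $a$ with $\|\mathbf z\|\le\eta$. Then there is $T\in[\eta,3\eta]$ such that $\Phi_a(t)\le-1$ and (3.3) hold for all $t\in[T,T+T^{-A}]$.*

*Proof.* (1) The first five terms of (3.2) are non-negative, so each is less than $3$. Choose $\mathbf m\in\mathbb Z^{2k+2}$ with $\|\gamma(t)-2\pi\mathbf m\|\le\pi$. Since $1-\cos\epsilon\ge2\epsilon^2/\pi^2$ for $|\epsilon|\le\pi$, the first term gives $\|\gamma(t)-2\pi\mathbf m\|\le4t^{-1/2}$. The second gives $a\le\sqrt{3t}$.

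Now apply Lemma 3.3 to the other three terms. All the resulting errors are $O(t^{-1/2})$, uniformly in $a$. So for $t\geq t_0$, with $t_0$ large enough,
$$|4\pi^2W(\mathbf m)-40|<2,\qquad(2\pi)^{2h}|D^*(\mathbf m)|<2,\qquad(2\pi)^{2h}|Z^*(\mathbf m)-aW(\mathbf m)^h|<2 .$$
The forms take integer values at $\mathbf m$. Hence $W(\mathbf m)=1$, $D^*(\mathbf m)=0$ and $Z^*(\mathbf m)=a$. By (3.1), $\mathbf z=X(\mathbf m)$ is a witness for $a$. Lemma 3.3 also gives (3.3).

(2) Take $\mathbf m$ and $T$ from Lemma 3.2. For large $\eta$, Lemma 3.3 applies throughout $[T,T+T^{-A}]$. There the first term of (3.2) is $O(1/\eta)$. Using (3.1), we get
$$\Phi_a(t)=(4\pi^2-40)^2-2+O\big((1+a^2)/\eta\big).$$
This is less than $-1$ for large $\eta$. The bound (3.3) follows as before. ∎

*Proof of Theorem 3.1.* Take $D$ and $Z$ as in (2.1), and take $Y=0$. The second item is Lemma 3.4(2).

If $a\notin S$ and $t\ge t_0$, then $\Phi_a(t)\ge1$ by Lemma 3.4(1), and $\Phi_a(t)\ge a^2/t-2$ by (3.2). The first bound gives the claim when $a^2\le3t$, and the second gives it when $a^2>3t$. ∎

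## 4 Sampling by Degree-1 Holonomic Sequences

We now realise rational trigonometric sums in coefficient sequences. The logarithmic factor below is needed only in Section 6.

**Theorem 4.1** (Sampling)**.** *Let $F_0,\dots,F_m$ be rational trigonometric sums and let $A\ge1$. There exist*

- *an integer $M\ge2$,*
- *a rational function $R\in\mathbb Q(x)$ with $R(0)=0$, and polynomials $P_0,\dots,P_m\in\mathbb Q[x]$,*
- *real numbers $t_n\to\infty$, and real numbers $E_n$ that are positive for large $n$,*

*such that the following hold for $\Lambda(x)=-\log(1-x^M)$, every $\nu\in\{0,\dots,m\}$ and $\ell\in\{0,1\}$.*

1. *For all large $T$, the interval $[T,T+T^{-A}]$ contains some $t_n$ with $M\mid n$.*
2. *As $n\to\infty$ through multiples of $M$,*
$$[x^n]\,P_\nu\Lambda^\ell e^R=E_n(\log t_n)^\ell\big(F_\nu(t_n)+O(t_n^{-2})\big).$$
3. *For all large $n$ with $M\nmid n$, we have $[x^n]\,P_\nu\Lambda^\ell e^R>0$.*

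Fix an integer $d\ge1$ that bounds the degrees of all phases in the $F_\nu$. Fix an integer $c\ge1$ that exceeds every exponent of $t$ in their amplitudes. Implied constants in this section may depend on the $F_\nu$ and on $A$.

### 4.1 Distributing the phases over roots of unity

Each singular point of $Pe^R$ will carry one phase. To keep $P$ and $R$ over $\mathbb Q$, the assignment of phases to points must respect the Galois action. Let $\mu_M$ be the group of $M$th roots of unity.

**Lemma 4.2.** *There are a multiple $M$ of $8$, phases $\phi_\zeta$ of degree at most $d$, and Laurent polynomials $Q_{\nu,\zeta}\in t^c\,\mathbb K[t^{-1}]$, indexed by $\zeta\in\mu_M$, with the following properties.*

1. *For every $\sigma\in\operatorname{Gal}(\mathbb Q(\mu_M)/\mathbb Q)$, we have $\sigma\phi_\zeta=\phi_{\sigma\zeta}$ and $\sigma Q_{\nu,\zeta}=Q_{\nu,\sigma\zeta}$.*
2. *The real function*
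$$G_{\nu,n}(t)=\sum_{\zeta\in\mu_M}\zeta^{-n}Q_{\nu,\zeta}(t)\,e^{\phi_\zeta(t)}$$
*equals $F_\nu(t)$ if $M\mid n$. If $M\nmid n$, it is at least $t^c$ for all large $t$.*

*Proof.* Let $\psi_1,\dots,\psi_s$ represent the Galois orbits of the phases occurring in the $F_\nu$. Put $M=2^{s+3}$. For $1\le j\le s$, let $\omega_j$ be a root of unity of order $2^{j+2}$.

Every $\zeta$ of order $2^{j+2}$ equals $\sigma\omega_j$ for some $\sigma$. The restriction of $\sigma$ to $\mathbb K$ is determined by $\zeta$, since $\mathbb K\subseteq\mathbb Q(\omega_j)$. We may therefore set $\phi_\zeta=\sigma\psi_j$. This maps the roots of order $2^{j+2}$ onto the orbit of $\psi_j$, with fibres of a common size $m_j$. For these $\zeta$, let $Q_{\nu,\zeta}$ be $1/m_j$ times the amplitude of $e^{\phi_\zeta}$ in $F_\nu$.

For all remaining $\zeta$ set $\phi_\zeta=0$ and
$$Q_{\nu,\zeta}=\begin{cases}\tfrac M2\,t^c&\text{if }\zeta=1,\\-t^c&\text{if }\zeta\text{ has order }M,\\0&\text{if }\zeta\in\{-1,i,-i\}.\end{cases}$$
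The first item holds because the $F_\nu$ are rational. Taking $\sigma$ to be complex conjugation shows that $G_{\nu,n}$ is real.

The roots of orders $8,\dots,M/2$ contribute $F_\nu(t)$ to $G_{\nu,n}(t)$ when $M\mid n$, and they contribute $O(t^{c-1})$ for every $n$. The sum of $\zeta^{-n}$ over the roots of order $M$ is $M/2$ if $M\mid n$, is $-M/2$ if $n\equiv M/2\pmod M$, and is $0$ otherwise. So the remaining roots contribute $0$ when $M\mid n$, and at least $Mt^c/2$ when $M\nmid n$. ∎

### 4.2 The generating function

Put $N=c+d+2$, and fix an integer $\kappa>\max(5N,A)$. For $\zeta\in\mu_M$, let $\chi_\zeta$ be the unique polynomial of degree less than $MN$ such that
$$\chi_\zeta\equiv1\pmod{(x-\zeta)^N},\qquad\chi_\zeta\equiv0\pmod{(x-\omega)^N}\quad\text{for }\omega\in\mu_M\setminus\{\zeta\}.$$
By uniqueness, $\sigma\chi_\zeta=\chi_{\sigma\zeta}$. With $\tau=1/(1-x^M)$, define
$$L=\sum_\zeta\chi_\zeta\,\phi_\zeta(\tau),\qquad P_\nu=\sum_\zeta\chi_\zeta\,\tau^{-c}Q_{\nu,\zeta}(\tau),\qquad R=\tau^\kappa+L-1-L(0).$$
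Each $\tau^{-c}Q_{\nu,\zeta}(\tau)$ is a polynomial in $1-x^M$. The sums defining $L$ and $P_\nu$ are Galois invariant, by Lemma 4.2(1). Hence $P_\nu\in\mathbb Q[x]$ and $L,R\in\mathbb Q(x)$, with $R(0)=0$. Note that $\Lambda=\log\tau$.

### 4.3 Localisation at the saddle points

Let $t_n\ge1$ be the solution of
$$M\kappa\,t^\kappa(t-1)=n.\tag{4.1}$$
Abbreviate $t=t_n$, $\rho=1-1/t$ and $\delta=t^{-1-2\kappa/5}$. Consider the kernel
$$K_n(\vartheta)=\exp\Big((1-\rho e^{i\vartheta})^{-\kappa}-t^\kappa-in\vartheta/M\Big),\qquad|\vartheta|\le\pi .$$
It is sharply concentrated at $\vartheta=0$.

**Lemma 4.3** (Proof in Appendix A)**.** *The following hold as $n\to\infty$.*

1. *If $\delta\le|\vartheta|\le\pi$, then $|K_n(\vartheta)|\le\exp(-t^{\kappa/5}/10)$.*
2. *The integral $J_n=\int_{-\delta}^{\delta}K_n(\vartheta)\,d\vartheta$ is real. For some constant $C>0$,*
$$J_n\sim\int_{-\delta}^{\delta}|K_n(\vartheta)|\,d\vartheta\sim C\,t^{-1-\kappa/2}.$$

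The other factors of the generating function are almost constant on the range where the kernel is concentrated. Put
$$g=P_\nu\Lambda^\ell e^L,\qquad x_\zeta(\vartheta)=\zeta\rho^{1/M}e^{i\vartheta/M}.$$

**Lemma 4.4.** *As $n\to\infty$, we have $|g(x_\zeta(\vartheta))|\le\exp(O(t^d))$ for $|\vartheta|\le\pi$. Uniformly for $|\vartheta|\le\delta$,*
$$g(x_\zeta(\vartheta))=t^{-c}(\log t)^\ell\Big(Q_{\nu,\zeta}(t)e^{\phi_\zeta(t)}+O(t^{-2})\Big).$$

*Proof.* Write $x=x_\zeta(\vartheta)$. Then $\tau=(1-\rho e^{i\vartheta})^{-1}$, so $|\tau|\le t$. Also $|\Lambda(x)|\le\log t$, since $\Lambda$ has non-negative Taylor coefficients. Hence $L(x)=O(t^d)$, and the first claim follows.

Now suppose that $|\vartheta|\le\delta$. Then $|x-\zeta|=O(1/t)$. So $\chi_\zeta(x)=1+O(t^{-N})$, and $\chi_\omega(x)=O(t^{-N})$ for $\omega\ne\zeta$. Moreover $|\tau^{-1}-t^{-1}|\le\delta$ and $|\tau-t|\le t^2\delta$. Since $t\delta\le t^{-N}$, we obtain
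$$\begin{aligned}L(x)&=\phi_\zeta(\tau)+O(t^{d-N})=\phi_\zeta(t)+O(t^{-c-2}),\\P_\nu(x)&=\tau^{-c}Q_{\nu,\zeta}(\tau)+O(t^{-N})=t^{-c}Q_{\nu,\zeta}(t)+O(t^{-c-2}),\\\Lambda(x)&=\log t+O(t^{-c-2}).\end{aligned}$$
The quantity $t^{-c}Q_{\nu,\zeta}(t)$ is bounded, and $|e^{\phi_\zeta(t)}|=1$. Multiplying the estimates gives the second claim. ∎

*Proof of Theorem 4.1.* For $t\ge1$, the left side of (4.1) has derivative at least $M\kappa t^\kappa$. Thus $t_n$ increases to infinity, and $t_{n+M}-t_n\le t_n^{-\kappa}$. The first item follows because $\kappa>A$.

We have $P_\nu\Lambda^\ell e^R=e^{-1-L(0)}\,g\,e^{\tau^\kappa}$, and this function is holomorphic in the unit disc. Apply Cauchy's formula on the circle $|x|=\rho^{1/M}$, divided into the $M$ arcs $x_\zeta([-\pi,\pi])$. This gives
$$[x^n]\,P_\nu\Lambda^\ell e^R=C_n\sum_{\zeta\in\mu_M}\zeta^{-n}\int_{-\pi}^{\pi}g(x_\zeta(\vartheta))K_n(\vartheta)\,d\vartheta,\qquad C_n=\frac{e^{t^\kappa-1-L(0)}}{2\pi M\rho^{n/M}}>0 .$$
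By Lemmas 4.3 and 4.4, the range $\delta\le|\vartheta|\le\pi$ contributes at most $\exp(O(t^d)-t^{\kappa/5}/10)$ to each integral. Since $\kappa/5>d$, this is $O(J_nt^{-c-2})$. By the same lemmas, the range $|\vartheta|\le\delta$ contributes
$$J_n\,t^{-c}(\log t)^\ell\Big(Q_{\nu,\zeta}(t)e^{\phi_\zeta(t)}+O(t^{-2})\Big).$$
Set $E_n=C_nJ_nt_n^{-c}$, which is positive for large $n$. Summing over $\zeta$, we find
$$[x^n]\,P_\nu\Lambda^\ell e^R=E_n(\log t_n)^\ell\big(G_{\nu,n}(t_n)+O(t_n^{-2})\big).$$
The second and third items now follow from Lemma 4.2(2). ∎

## 5 Positivity for Degree-1 Holonomic Sequences

We combine the two preceding sections.

**Theorem 5.1.** *Let $S\subseteq\mathbb N$ be computably enumerable. There are $R\in\mathbb Q(x)$ with $R(0)=0$, polynomials $P_0,P_1,P_2\in\mathbb Q[x]$, and an integer $n_0>\max_\nu\deg P_\nu$ such that the sequences*
$$u^{(a)}_n=[x^{n+n_0}]\,(P_0+aP_1+a^2P_2)\,e^R\qquad(a\in\mathbb N)$$
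*have the following properties.*

1. *If $a\notin S$, then $u_n^{(a)}>0$ for every $n\ge0$.*
2. *If $a\in S$, then $u_n^{(a)}<0$ for infinitely many $n$.*
3. *From $a$ one can compute a degree-1 recurrence and initial values for $\langle u^{(a)}_n\rangle_n$. The order is bounded independently of $a$.*

*Proof.* Apply Theorem 4.1 to the sums $F_0,F_1,F_2$ and the exponent $A$ of Theorem 3.1. Let $f_n=[x^n](P_0+aP_1+a^2P_2)e^R$.

If $M\nmid n$, then Theorem 4.1(3) gives $f_n>0$ beyond a threshold that is independent of $a$. If $M\mid n$, then
$$f_n=E_n\Big(\Phi_a(t_n)+O\big((1+a^2)t_n^{-2}\big)\Big),\tag{5.1}$$
with an implied constant that is independent of $a$.

Suppose that $a\notin S$. Then $\Phi_a(t_n)\ge(1+a^2)/(4t_n)$ once $t_n\ge t_0$. So (5.1) is also positive beyond a threshold independent of $a$. Choosing $n_0$ above both thresholds and above the degrees of the $P_\nu$ gives the first item.

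Suppose that $a\in S$. By Theorems 3.1(2) and 4.1(1), we have $\Phi_a(t_n)\le-1$ for infinitely many multiples $n$ of $M$. The second item follows from (5.1).

The polynomial $P_0+aP_1+a^2P_2$ is non-zero, since $f_n>0$ for some $n$. Lemma 2.1 therefore gives the third item. Here $R$, the $P_\nu$ and $n_0$ are finite data depending only on $S$, so they can be built into the algorithm. ∎

**Corollary 5.2.** *There is an integer $r$ such that, for rational holonomic sequences of degree 1 and order at most $r$, Positivity is $\Pi^0_1$-complete and Ultimate Positivity is undecidable. Indeed, no algorithm distinguishes those sequences whose terms are all strictly positive from those with infinitely many negative terms.*

*Proof.* Positivity lies in $\Pi^0_1$, because each term can be computed exactly. For the rest, take $S$ to be the halting set in Theorem 5.1. ∎

**Corollary 5.3.** *There are a rational degree-1 holonomic sequence $\langle w_n\rangle_n$ and an integer $d$ such that the set*
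$$\{(c_0,\dots,c_d)\in\mathbb Z^{d+1}:\ c_0w_n+\dots+c_dw_{n+d}\ge0\text{ for all }n\ge0\}$$
*is $\Pi^0_1$-complete.*

*Proof.* Take $S$ to be the halting set in Theorem 5.1. Put $w_n=[x^{n+1}]e^R$ and $d=n_0-1$. The sequence $\langle w_n\rangle_n$ has degree 1 by Lemma 2.1(2). Since $\deg P_\nu\le d$, the term $u^{(a)}_n$ is a linear combination of $w_n,\dots,w_{n+d}$. Its rational coefficients are independent of $n$ and computable from $a$. It remains only to clear denominators. ∎

**Remark 5.4.** Ibrahim and Salvy [8] decide Positivity for Poincaré-type recurrences with a unique simple dominant characteristic root, provided that the initial values are generic. That proviso cannot be removed, even at degree 1.

The recurrences of Theorem 5.1 are of Poincaré type, as their leading coefficient has degree exactly one. Multiply the differential equation in Lemma 2.1(2) by $1-\lambda x$, where the integer $\lambda$ exceeds the modulus of every characteristic root. The same sequence then satisfies a degree-1 recurrence for which $\lambda$ is the unique dominant root, and is simple.

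## 6 Ultimate Positivity versus Positivity

In Theorem 5.1, a single witness produces infinitely many negative terms. We now use a logarithmic term to ensure that each witness produces only finitely many. This raises the degree by one.

**Theorem 6.1.** *There is an integer $r$ such that Ultimate Positivity is $\Sigma^0_2$-complete for rational holonomic sequences of degree at most 2 and order at most $r$. In particular, it is not Turing reducible to the Positivity Problem for rational holonomic sequences of any order and degree.*

Fix a computably enumerable $\mathcal S\subseteq\mathbb N^2$, with sections $\mathcal S_a=\{j:(a,j)\in\mathcal S\}$, such that $\{a:\mathcal S_a\text{ is finite}\}$ is $\Sigma^0_2$-complete. For instance, $\mathcal S_a$ may be the domain of the $a$th partial computable function [21].

**Lemma 6.2.** *There are even polynomials $D,Z,Y$ such that, for each $a\in\mathbb N$, the set*
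$$\mathcal Y_a=\{Y(\mathbf z):\mathbf z\text{ is a witness for }a\}\subseteq\mathbb N$$
*is finite if and only if $\mathcal S_a$ is finite. Moreover, every $y\in\mathcal Y_a$ that is large in terms of $a$ is attained at a witness with $\|\mathbf z\|\le e^y$.*

*Proof.* With $\Pi$ and $\Xi$ as in Theorems 2.3 and 2.4, consider the system
$$\Pi(a,j,s_1,\dots,s_l,v_1,\dots,v_l)=0,\qquad\Xi(v_\lambda,s_\lambda,\mathbf b_\lambda)=0\quad(1\le\lambda\le l)$$
in natural numbers. Let $D$ be the sum of the squares of the left sides. Let $Z=a$ and $Y=j+\sum_\lambda(s_\lambda+v_\lambda)$. Then replace every variable by a sum of four squares.

Fix $a$. Each $j\in\mathcal S_a$ determines the $s_\lambda$ and $v_\lambda$ uniquely. So it contributes exactly one value to $\mathcal Y_a$, and that value is at least $j$. No other $j$ contributes. This proves the first assertion.

If $Y=y$, then $j,s_\lambda,v_\lambda\le y$, and the $\mathbf b_\lambda$ can be chosen of norm at most $\exp((\log(y+2))^C)$. For large $y$ these bounds, and $a$ itself, are below $e^y$. Passing to four squares does not increase them. ∎

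Construct $\Phi_a$ and $\tilde Y^*$ from these polynomials as in Section 3, and put
$$\Psi_a(t)=\tilde Y^*(t)^2\,\Phi_a(t)+\log t .$$

**Lemma 6.3.** *If $\mathcal S_a$ is finite, then $\Psi_a(t)\ge1$ for all large $t$. Otherwise, $\Psi_a\le-1$ on $[T,T+T^{-A}]$ for arbitrarily large $T$.*

*Proof.* Suppose that $\mathcal S_a$ is finite, and let $t\ge t_0$. If $\Phi_a(t)\ge0$, then $\Psi_a(t)\ge\log t$. If $\Phi_a(t)<0$, then Lemma 3.4(1) and the finiteness of $\mathcal Y_a$ bound $|\tilde Y^*(t)|$ in terms of $a$ alone. Since $\Phi_a\ge-2$, in both cases $\Psi_a(t)\ge\log t-O_a(1)$.

Suppose that $\mathcal S_a$ is infinite. Take a large $y\in\mathcal Y_a$, attained at a witness with $\|\mathbf z\|\le e^y$. Choose a power $\eta$ of $3+2\sqrt2$ in $[e^y,6e^y]$. On the interval supplied by Lemma 3.4(2), we have $\Phi_a\le-1$, $\tilde Y^*\ge y$ and $\log t\le y+3$. Hence $\Psi_a\le-y^2+y+3\le-1$ there. ∎

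*Proof of Theorem 6.1.* Ultimate Positivity lies in $\Sigma^0_2$ by its definition.

For hardness, write $(\tilde Y^*)^2\Phi_a=F_0+aF_1+a^2F_2$, with $F_0,F_1,F_2$ rational, and put $F_3=1$. Apply Theorem 4.1 to these four sums, and let
$$f=(P+P_3\Lambda)e^R,\qquad P=P_0+aP_1+a^2P_2 .$$
For large $n$ with $M\nmid n$, the coefficient $[x^n]f$ is positive. For $M\mid n$, it equals
$$E_n\big(\Psi_a(t_n)+O_a(t_n^{-2}\log t_n)\big).$$
By Lemma 6.3 and Theorem 4.1(1), the coefficients of $f$ are ultimately non-negative if and only if $\mathcal S_a$ is finite.

We have $P_3\ne0$ by Theorem 4.1(3). The rational function $H=(P/P_3+\Lambda)'$ is non-zero, because $\Lambda$ is not rational. Moreover
$$\frac{d}{dx}\left(\frac1H\,\frac{d}{dx}\,\frac{f}{P_3e^R}\right)=0 .$$
After multiplication by $e^R$, this is a linear equation of order two over $\mathbb Q(x)$. Its coefficients are computable from $a$ and have bounded degrees. By Lemma 2.1(1), a computable tail of the coefficient sequence is holonomic of degree at most 2 and bounded order. This completes the reduction.

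Finally, Positivity lies in $\Pi^0_1$, and no $\Sigma^0_2$-complete set is computable from a $\Pi^0_1$ set. ∎

## 7 Conclusions

Undecidability of Positivity begins at degree 1 at the latest. The approach of [12] therefore cannot be extended to a decision procedure for degree-1 sequences of all orders, whatever becomes of the conjectures on periods. The interreducibility of Positivity and Ultimate Positivity proved there also fails at degree 2 and high order.

Our results do not settle Positivity or Minimality at order two. The order obtained here is enormous, and we have not tried to reduce it. We also do not know whether Ultimate Positivity is $\Sigma^0_2$-complete at degree 1.

The construction relies on irregular singularities of the generating function, which appear in the recurrence as repeated characteristic roots. It would be interesting to know whether Positivity remains undecidable when all characteristic roots are distinct.

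## Appendix A. Proof of Lemma 4.3

Write $\psi(w)=(1-w)^{-\kappa}$, so that $\psi(\rho)=t^\kappa$. We may assume that $\rho\ge1/2$.

(1) For $|\vartheta|\le\pi$ we have
$$|1-\rho e^{i\vartheta}|^2=t^{-2}+4\rho\sin^2(\vartheta/2)\ge t^{-2}(1+s),\qquad\text{where }s=t^2\vartheta^2/5 .$$
Since $\kappa\ge2$, it follows that $|\psi(\rho e^{i\vartheta})|\le t^\kappa/(1+s)$. Hence
$$\log|K_n(\vartheta)|\le-t^\kappa\frac{s}{1+s}\le-\frac{t^\kappa}{10}\min(1,t^2\vartheta^2).$$
If $|\vartheta|\ge\delta$, the minimum is at least $t^{-4\kappa/5}$. This proves the first item.

(2) Let $\theta=w\,d/dw$. By (4.1),
$$(\theta\psi)(\rho)=\kappa\rho t^{\kappa+1}=n/M .$$
So the exponent in $K_n$ vanishes to second order at $\vartheta=0$. Put
$$V=(\theta^2\psi)(\rho)=\kappa\rho t^{\kappa+1}+\kappa(\kappa+1)\rho^2t^{\kappa+2}\sim\kappa(\kappa+1)t^{\kappa+2}.$$
The Taylor coefficients of $\psi$ are positive, so $|(\theta^3\psi)(\rho e^{i\vartheta})|\le(\theta^3\psi)(\rho)=O(t^{\kappa+3})$. Also $t^{\kappa+3}\delta^3=t^{-\kappa/5}$. Taylor's theorem therefore gives, uniformly for $|\vartheta|\le\delta$,
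$$K_n(\vartheta)=e^{-V\vartheta^2/2}\big(1+O(t^{-\kappa/5})\big).$$
Since $V\delta^2\asymp t^{\kappa/5}\to\infty$, the integrals of $K_n$ and of $|K_n|$ over $[-\delta,\delta]$ are both asymptotic to $\sqrt{2\pi/V}$. Finally, $J_n$ is real because $K_n(-\vartheta)=\overline{K_n(\vartheta)}$. ∎
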